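\documentclass[12pt]{amsproc}
\usepackage{amssymb}
\newtheorem{theorem}{\sc Theorem}[section]
\newtheorem{lemma}[theorem]{\sc Lemma}
\newtheorem{proposition}[theorem]{\sc Proposition}
\newtheorem{corollary}[theorem]{\sc Corollary}
\newtheorem{problem}[theorem]{\sc Problem}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}

\begin{document}
\title[Multilinear commutators]
{A short proof of Shumyatsky's theorem on multilinear commutators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $w$ be a multilinear commutator. Shumyatsky showed that the verbal
subgroup $w(G)$ of a residually finite group $G$ is locally finite if all
products of at most 896 $w$-values have order dividing a fixed integer $n$.
We give a simpler proof. It needs the hypothesis only for single $w$-values.
\end{abstract}
\maketitle

\section{Introduction}

Zelmanov's solution of the Restricted Burnside Problem shows that the identity
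$x^n\equiv1$ forces a residually finite group to be locally finite. It is
natural to replace $x$ by another word $w$ and to examine the subgroup $w(G)$
generated by the $w$-values. The following question is from \cite{sh00}.

\begin{problem}\label{problem}
Is $w(G)$ locally finite for every residually finite group $G$ satisfying
the identity $w^n\equiv1$?
\end{problem}

We are concerned with multilinear commutators. A single variable is such a
word, and so is $[u,v]$ whenever $u$ and $v$ are multilinear commutators with
no variable in common. The weight of the word is the number of its variables.
The basic examples are $\delta_0=x$ and $\delta_{k+1}=[\delta_k,\delta_k]$,
with the two copies of $\delta_k$ written in disjoint sets of variables.
Thus $\delta_k(G)=G^{(k)}$.

For multilinear commutators, Shumyatsky answered Problem \ref{problem}
positively when $n$ is a prime power \cite{sh00}. For general $n$, positive
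results were obtained by restricting the orders of products of $w$-values.
The number of factors depends on $n$ in \cite{ss}, and it is 68 for $w=[x,y]$
in \cite{sh11}. The main theorem of \cite{sh12} gives one constant for all
$w$ and $n$.

\begin{theorem}[Shumyatsky]\label{old}
For a multilinear commutator $w$ and a residually finite group $G$, the
subgroup $w(G)$ is locally finite provided that all products of at most
$896$ $w$-values have order dividing a fixed positive integer $n$.
\end{theorem}

The proof in \cite{sh12} bounds the Fitting height of finite soluble groups
by combining three substantial results: the Nikolov--Segal bound on
commutator width \cite{ns}, the work of Flavell, Guest and Guralnick on
subgroups generated by four conjugates \cite{fgg}, and the Hall--Higman bound
in terms of the exponent \cite{hh}. Nonsoluble groups are then treated by an
induction on three parameters. Khukhro and Shumyatsky \cite{ks} later corrected
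an error in one lemma of \cite{sh12} by means of a general theorem on
nonsoluble length. Their version, the simplest known to us, relies on the
same bound for the Fitting height.

Our proof uses none of these results, and it gives more.

\begin{theorem}\label{main}
Let $w$ be a multilinear commutator and let $n\geq1$. If a residually finite
group $G$ satisfies the identity $w^n\equiv1$, then $w(G)$ is locally finite.
\end{theorem}

This contains Theorem \ref{old} and answers Problem \ref{problem} for all
multilinear commutators. Products of $w$-values become unnecessary because of
Lemma \ref{free}. In effect it says that if a value of an arbitrary word $u$
in a finite $p$-group $P$ moves a point of a $P$-set $\Omega$, then $u^p$ is
not an identity of $C_p\wr_\Omega P$. The reason is simply that subgroups of
free groups are free. We apply this one observation to both the soluble and
the nonsoluble layers of a finite group.

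Besides textbook material we quote Zelmanov's theorem on Lie algebras
\cite{ze}, its companion due to Wilson and Zelmanov \cite{wz}, and Jones's
theorem on identities of simple groups \cite{jo}. All three are needed in
\cite{sh12} as well, and they are stated in Section 3. The classification of
finite simple groups enters only through Jones's theorem.

Several ideas are borrowed. The use of freeness in Lemma \ref{free} is
modelled on Higman's proof that $F/R'$ is torsion-free for a normal subgroup
$R$ of a free group $F$ \cite{hi}. The reductions in Lemma \ref{commute} and
the statement of Lemma \ref{layers}(a) belong to Hall--Higman theory
\cite{hh}, where tensor decompositions are also a familiar tool \cite{be}.
The result closest to Proposition \ref{length} is that of Contreras-Rojas and
Shumyatsky \cite{cs}, who bounded the number of non-$p$-soluble factors under
the same hypothesis. We follow \cite{ks,cs} in using the action on the simple
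factors of the socle, and \cite{cs} in treating one odd prime at a time.
Lemmas \ref{soluble} and \ref{lie} are variants of lemmas used in
\cite{sh00,sh12}, and we include their proofs. Finally, the preprint
\cite{flp} announces a bound for the Fitting height of a finite soluble group
in terms of an arbitrary identity. We have not verified it and do not use it;
together with \cite{ks} it would give another route to Proposition
\ref{series}, and hence to Theorem \ref{main}.

\section{Some results on finite groups}

In this section $p$ is an odd prime, $P$ is a finite $p$-group, and $\F$ is
the algebraic closure of $\F_p$. Modules are finite-dimensional right modules.

Let $V$ be an $\F P$-module. Call $z\in P$ \emph{inert on $V$} if it acts
trivially on every $P$-set $\Omega$ whose permutation module $\F\Omega$ is a
section of $V$. The inert elements form a normal subgroup of $P$. Call $z$
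\emph{quadratic on $V$} if $V(z-1)^2=0$. For an $\F_pP$-module $V$ these terms
refer to $V\otimes\F$.

\begin{lemma}\label{inert}
{\rm (a)} Quadratic elements are inert.

{\rm (b)} Suppose that $V=\bigoplus V_i$, where the $V_i$ are nonzero
subspaces permuted by $P$. If $z$ is inert on $V$, then $z$ lies in the
stabilizer $P_i$ of each $V_i$ and is inert on the $P_i$-module $V_i$.
\end{lemma}

\begin{proof}
(a) If $z$ moves $\omega\in\Omega$, then $\omega,\omega z,\omega z^2$ are
distinct because $p$ is odd. Hence $\omega(z-1)^2\neq0$ in $\F\Omega$.

(b) If $\F\Delta$ is a section of the $P_i$-module $V_i$, then the induced
module is a section of $V$. It is the permutation module on
$\Delta\times_{P_i}P$, so $z$ acts trivially on this set. Since $P_i$ is a
$p$-group, we may take $\Delta$ to be a point, which gives $z\in P_i$.
Arbitrary $\Delta$ give the second assertion.
\end{proof}

\begin{lemma}\label{free}
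Let $V=M/N$ be elementary abelian, where $N\leq M$ are normal subgroups of
$P$. If $u$ is any word such that $P$ satisfies $u^p\equiv1$, then all
$u$-values in $P$ are inert on $V$.
\end{lemma}

\begin{proof}
Let $\F\Omega$ be a section of $V\otimes\F$. The group $V\rtimes P$ is a
quotient of $\{(a,b)\in P\times P\mid aM=bM\}$, so it satisfies $u^p\equiv1$.
As an $\F_pP$-module, $V\otimes\F$ is a direct sum of copies of $V$. The
identity therefore passes to $\F\Omega\rtimes P$ and to its subgroup
$W=\F_p\Omega\rtimes P=C_p\wr_\Omega P$.

Regard $u$ as an element of a free group $\Gamma$, and suppose that
$\varphi(u)$ moves a point $\omega\in\Omega$ for some homomorphism
$\varphi:\Gamma\to P$. Let $S$ be the stabilizer of $\omega$ in $\Gamma$ and
put $T=\langle S,u\rangle$. Since $\ker\varphi\leq S<T$, there is an
epimorphism $T\to\Z/p\Z$ that vanishes on $S$. It does not vanish on $u$.
The group $T$ is free, so this epimorphism lifts to a homomorphism
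$$\theta:T\to\Z/p^2\Z.$$
Then $\theta(S)\leq p\Z/p^2\Z\cong\F_p$ and $\theta(u^p)\neq0$.

The monomial representation induced from $\theta|_S$ is a homomorphism
$\Gamma\to W$ lifting $\varphi$. It sends $f\in\ker\varphi$ to an element of
$\F_p\Omega$ whose $\omega$-coordinate is $\theta(f)$. Taking $f=u^p$, we
obtain a nontrivial value of $u^p$ in $W$, a contradiction.
\end{proof}

The next lemma shows that inert elements are scarce. We use Alperin's lemma
\cite[III.12.1]{hu}: for odd $p$, a maximal elementary abelian normal subgroup
of a finite $p$-group contains every element of order $p$ that centralizes it.

\begin{lemma}\label{commute}
Let $P$ act on a finite $p'$-group $Q$, and let $V$ be an
$\F[Q\rtimes P]$-module. Let $A$ be a normal subgroup of $P$ generated by
elements of order $p$ that are inert on $V$. Then $[Q,A']$ acts trivially
on $V$.
\end{lemma}

\begin{proof}
Take a counterexample with $|Q|+\dim V$ minimal. Then $Q$ is faithful on $V$,
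and $A'$ centralizes every proper $P$-invariant subgroup of $Q$. By coprime
action, $Q$ has $P$-invariant Sylow subgroups for all primes, and
$[Q,A',A']=[Q,A']$. Hence $Q$ has prime-power order and $Q=[Q,A']$. The
centralizer of $\Phi(Q)$ is normal in $QP$ and contains $A'$, so it contains
$Q$. Thus $U=Q/Z(Q)$ is elementary abelian.

The common eigenspaces of $Z(Q)$ in $V$ are $Q$-invariant and are permuted by
$P$. If there were more than one, Lemma \ref{inert}(b) and minimality would
show that $[Q,A']$ is trivial on each. So $Z(Q)$ acts by scalars and is
centralized by $P$. Commutation now defines a nondegenerate $P$-invariant
alternating form on $U$, and $U=[U,A']\neq0$.

In particular, the image $\bar A$ of $A$ in $\bar P=P/C_P(U)$ is nonabelian.
Let $E$ be a maximal elementary abelian normal subgroup of $\bar P$. By
Alperin's lemma $[E,\bar A]\neq1$. Let $\Omega$ be the $P$-set consisting of
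the kernels of the irreducible $E$-submodules of $U$. These kernels have index
at most $p$ in $E$ and trivial intersection. If $\bar A$ normalized each
$D\in\Omega$, it would centralize each $E/D$, and therefore $E$. So $A$ acts
nontrivially on $\Omega$. We obtain a contradiction by showing that $\F\Omega$
is a section of $V$.

Write $U=\bigoplus_{D\in\Omega}U_D$, where $U_D$ is the sum of the irreducible
$E$-submodules with kernel $D$. This sum is orthogonal: if $D\not\leq D_1$,
then $U_{D_1}=[U_{D_1},D]$ is orthogonal to $C_U(D)\geq U_D$. Let $R_D$ be the
linear span in ${\rm End}\,V$ of the preimage of $U_D$ in $Q$. Since the form
is nondegenerate on $U_D$, the algebra $R_D$ is isomorphic to $M_d(\F)$ with
$d^2=|U_D|>1$. The $R_D$ commute with one another, so they generate their
tensor product.

The stabilizer of $D$ in $P$ acts on $R_D$ as a $p$-subgroup of $PGL_d(\F)$.
In a suitable basis this subgroup is unitriangular, and so fixes the matrix
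unit $e_{1d}$. Hence we can choose nonzero $x_D\in R_D$ such that $x_D^2=0$ and
$t^{-1}x_Dt=x_{D^t}$ for all $t\in P$. Their product $x$ is nonzero and
commutes with $P$. Consider the $P$-homomorphism
$$V\to V\otimes\F\Omega,\qquad v\mapsto\sum_{D\in\Omega}vx_D\otimes D.$$
It sends $v\prod_{D\neq D_1}x_D$ to $vx\otimes D_1$, so its image contains
$Vx\otimes\F\Omega$. The $P$-module $Vx$ has a nonzero fixed vector. Thus the
image contains a copy of $\F\Omega$, as required.
\end{proof}

For a finite $p$-soluble group $G$, put $G_0=1$ and
$G_{i+1}/G_i=O_{p',p}(G/G_i)$. Recall \cite[Section 6.3]{go} that if
$O_{p'}(G)=1$, then $O_p(G)$ contains its centralizer and $G/O_p(G)$ is
faithful on $O_p(G)/\Phi(O_p(G))$. Likewise, if $O_p(G)=1$, then $O_{p'}(G)$
contains its centralizer.

\begin{lemma}\label{layers}
Let $P$ be a Sylow $p$-subgroup of a finite $p$-soluble group $G$.

{\rm (a)} Every abelian normal subgroup $B$ of $P$ lies in $G_2$.

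{\rm (b)} If $P$ satisfies $u^p\equiv1$, then $u(P)\leq G_3$.
\end{lemma}

\begin{proof}
We may assume that $O_{p'}(G)=1$. Put $V=G_1/\Phi(G_1)$, $\bar G=G/G_1$ and
$Q=O_{p'}(\bar G)$. Then $\bar G$ is faithful on $V$, and $\bar P$ is faithful
on $Q$. Lemma \ref{commute} therefore shows that
\begin{equation}\label{star}
\text{the elements of order $p$ in $\bar P$ that are inert on $V$ commute.}
\end{equation}

(a) A quadratic element of $\bar P$ is inert and has order dividing $p$, so
any two such elements commute. All elements of $\bar B$ are quadratic, because
$[G_1,B,B]=1$. Put
$$M=\bar P\cap O_{p',p}(\bar G),\qquad N=N_{\bar G}(M),\qquad
C=\langle\bar B^N\rangle.$$
The subgroup $[M,C]$ is generated by the $N$-conjugates of
$[M,\bar B]\leq M\cap\bar B$. These consist of quadratic elements of $\bar P$,
so $\bar B$ centralizes $[M,C]$. As $[M,C]$ is normal in $N$, we get
$[M,C,C]=1$. Hence $C$ induces a $p$-group of automorphisms of $M$.

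By the Frattini argument $\bar G=QN$, so $CQ/Q$ is normal in $\bar G/Q$. It
induces a $p$-group on the self-centralizing subgroup $MQ/Q=O_p(\bar G/Q)$,
and so is itself a $p$-group. Therefore $C\leq MQ$ and $B\leq G_2$.

(b) By Lemma \ref{free} and (\ref{star}), the normal subgroup $u(\bar P)$ of
$\bar P$ is abelian. Apply (a) to $\bar G$.
\end{proof}

\begin{proposition}\label{length}
Suppose that a Sylow $p$-subgroup $P$ of a finite group $G$ satisfies
$\delta_k^{p^e}\equiv1$. Then $G$ has a normal series, of length bounded in
terms of $k$ and $e$, in which each factor is a $p$-group, a $p'$-group, or a
subgroup of a direct product of automorphism groups of nonabelian simple
sections of $G$.
\end{proposition}

\begin{proof}
Let $u_0,u_1,u_2,\dots$ be the sequence of words
$$\delta_0,\ \delta_1,\ \dots,\ \delta_k,\ \delta_k^p,\ \delta_k^{p^2},\ \dots$$
We bound the length by induction on $j$, assuming that $P$ satisfies
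$u_j\equiv1$. If $j=0$, then $G$ is a $p'$-group. Let $j\geq1$ and put
$B=u_{j-1}(P)$. Either $B$ is abelian, or $P$ satisfies $u_{j-1}^p\equiv1$.

If $G$ is $p$-soluble, Lemma \ref{layers} gives $B\leq G_3$. So the Sylow
$p$-subgroups of $G/G_3$ satisfy $u_{j-1}\equiv1$, and by induction $G$ has
$p$-length at most $3j$.

In general, this bound applies to the largest normal $p$-soluble subgroup of
$G$, which we may therefore factor out. The socle of $G$ is then a direct
product of nonabelian simple groups $S_i$ of order divisible by $p$, and its
centralizer is trivial. The subgroups $T_i=P\cap S_i$ are nontrivial and are
permuted by $P$. Put $V=\prod T_i/\Phi(T_i)$. The elements of $B$ are inert on
$V$: if $B$ is abelian they are quadratic, and otherwise Lemma \ref{free}
applies. By Lemma \ref{inert}(b), $B$ lies in the normal subgroup
$K=\bigcap N_G(S_i)$. Now $K$ embeds in $\prod{\rm Aut}\,S_i$, and the
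induction hypothesis applies to $G/K$.
\end{proof}

\section{Bounding the orders of finite quotients}

From now on groups may be infinite, and $k,n\geq1$ are fixed. In any group the
set of $\delta_k$-values is closed under conjugation, inversion and taking
commutators.

\begin{lemma}\label{soluble}
Let $w$ be a multilinear commutator and $\pi$ a set of primes. If all
$w$-values in a soluble group $G$ are $\pi$-elements, then $w(G)$ is a locally
finite $\pi$-group.
\end{lemma}

\begin{proof}
For a normal subgroup $N$, let $N_w$ be the subgroup generated by those
$w$-values of $G$ that lie in $N$. Then $[N,w(G)]\leq N_w$. This is clear for
$w=x$, while for $w=[u,v]$ the three subgroups lemma and induction give
$$[N,w(G)]\leq[N,u(G),v(G)]\,[N,v(G),u(G)]\leq[N_u,v(G)]\,[u(G),N_v]\leq N_w.$$

Periodic soluble groups are locally finite. So it suffices to factor out the
largest normal $\pi$-subgroup of $G$ and prove that then $w(G)=1$. The Fitting
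subgroup $F$ is locally nilpotent, so its $\pi$-elements form a normal
subgroup of $G$, which is now trivial. Hence $F_w=1$ and $w(G)\leq C_G(F)$.
In a soluble group $C_G(F)\leq F$, and therefore $w(G)=F_w=1$.
\end{proof}

Jones's theorem \cite{jo}, combined with the classification, says that only
finitely many nonabelian finite simple groups satisfy a given nontrivial
identity.

\begin{proposition}\label{series}
There are $c$ and $s$, depending only on $k$ and $n$, such that every finite
group satisfying $\delta_k^n\equiv1$ has a subnormal series of length at most
$s$ in which each factor is nilpotent or embeds in a direct product of groups
of order at most $c$.
\end{proposition}

\begin{proof}
Consider the nonabelian finite simple groups satisfying $\delta_k^n\equiv1$.
Let $c$ bound the orders of their automorphism groups, and let $\pi$ be the
finite set of odd primes that divide $n$ or the order of one of them.

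Apply Proposition \ref{length} with one prime $p\in\pi$, then with the next
prime to each of the resulting $p'$-factors, and so on. This yields a series
of bounded length whose factors either have the required form or are
$\pi'$-groups. A $\pi'$-factor $T$ has no nonabelian composition factor, so it
is soluble. Its $\delta_k$-values are $2$-elements, so $T^{(k)}$ is a
$2$-group by Lemma \ref{soluble}. Thus $T$ can be refined into $k+1$ nilpotent
factors.
\end{proof}

We recall the Lie methods that we need. Let $p$ be any prime, let $M$ be a
finitely generated group, and let $M=D_1\geq D_2\geq\cdots$ be its dimension
series in characteristic $p$. Each $M/D_i$ is a finite $p$-group, and every
normal subgroup of $p$-power index contains some $D_i$. Commutators and $p$th
powers make $\mathcal L=\bigoplus D_i/D_{i+1}$ a restricted Lie algebra, which
is generated as such by $D_1/D_2$ \cite[Chapters 11 and 12]{ddms}. Let $L$ be
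the ordinary Lie subalgebra generated by $D_1/D_2$.

If $M$ satisfies a nontrivial identity, then $L$ satisfies a polynomial
identity \cite[Theorem 1]{wz}. Zelmanov's theorem \cite[Theorem 1.1]{ze} states
that a Lie algebra with a polynomial identity is nilpotent if it has a finite
generating set in which all commutators, including the generators themselves,
are ad-nilpotent.

For the rest of this section $G$ is a group satisfying $\delta_k^n\equiv1$.

\begin{lemma}\label{lie}
If $M\leq G$ is generated by finitely many $\delta_k$-values of $G$, then for
each prime $p$ the finite $p$-quotients of $M$ have bounded order.
\end{lemma}

\begin{proof}
Let $p^e$ be the $p$-part of $n$. A commutator $g$ in the generators is a
$\delta_k$-value, so $g^{p^e}$ has $p'$-order and lies in every $D_i$. The
corresponding Lie commutator $\ell\in L$ therefore satisfies
$\ell^{[p^e]}=0$, and in particular is ad-nilpotent. By the theorems just
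quoted, $L$ is nilpotent and so has a finite basis of such commutators. Their
iterated $p$th powers span $\mathcal L$. Hence $\mathcal L$ is finite, and the
series $D_i$ becomes constant.
\end{proof}

\begin{lemma}\label{nilpotent}
Let $H\leq G$ be generated by finitely many $\delta_k$-values of $G$, and let
$N$ have finite index in $H$. Then the finite nilpotent quotients of $N$ have
bounded order.
\end{lemma}

\begin{proof}
We first show that $N/N'$ is finite. For this we may replace $N$ by its normal
core. Let $T/N'$ be the torsion subgroup of the finitely generated abelian
group $N/N'$, and use bars for images in $H/T$. If $a\in N$ and $x$ is one of
the given generators of $H$, then
$$[a,x,x]=[(x^{-1})^a,x]^x$$
is a $\delta_k$-value lying in $N$. Since $\bar N$ is torsion-free, we get
$[\bar a,\bar x,\bar x]=1$. Hence
$[\bar a,\bar x]^n=[\bar a,\bar x^n]=1$, and so $[\bar a,\bar x]=1$. Thus
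$\bar N$ is central in $\bar H$, and $\bar H'$ is finite by Schur's theorem.
The abelian group $\bar H/\bar H'$ is finite as well. Therefore $\bar N=1$ and
$N/N'$ is finite.

Applying this $k$ times, we see that $M=N^{(k)}$ has finite index in $H$. So
$M$ is finitely generated, and hence generated by finitely many
$\delta_k$-values. The order of a finite nilpotent quotient of $N$ involves
only primes dividing $|N/N'|$. It remains to apply Lemma \ref{lie} to $M$ for
each of these primes.
\end{proof}

\begin{proposition}\label{order}
If $H\leq G$ is generated by finitely many $\delta_k$-values of $G$, then the
finite quotients of $H$ have bounded order.
\end{proposition}

\begin{proof}
We prove by induction on $t$ that, for each subgroup $N$ of finite index in
$H$, there is a bound on the orders of those finite quotients of $N$ that have
a series of length at most $t$ with factors as in Proposition \ref{series}.
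The case $t=0$ is trivial, and the case $t=s$, $N=H$ is the proposition.

Let $N/N_1$ be the top factor of such a series. Either it is nilpotent, and
its order is bounded by Lemma \ref{nilpotent}, or $N_1$ is an intersection of
subgroups of index at most $c$ in $N$. A finitely generated group has only
finitely many subgroups of each finite index. So there are only finitely many
possibilities for $N_1$, and the induction hypothesis applies to each of them.
\end{proof}

\section{Main results}

\begin{proof}[Proof of Theorem \ref{main}]
Let $k$ be the weight of $w$. Every $\delta_k$-value is a $w$-value. This is
clear for $k=1$. If $w=[u,v]$, then by induction every $\delta_{k-1}$-value is
both a $u$-value and a $v$-value, and the claim follows. Thus $G$ satisfies
$\delta_k^n\equiv1$.

Any finite subset of $G^{(k)}$ lies in a subgroup $H$ generated by finitely
many $\delta_k$-values. This subgroup is residually finite, and its finite
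quotients have bounded order by Proposition \ref{order}. So $H$ is finite, and
$G^{(k)}$ is locally finite. By Lemma \ref{soluble}, applied to $G/G^{(k)}$
with $\pi$ the set of all primes, $w(G)/G^{(k)}$ is locally finite too. Local
finiteness is preserved by extensions, and the theorem follows.
\end{proof}

Theorem \ref{old} is a special case. The corollary on varieties in
\cite{sh12} can be strengthened in the same way.

\begin{corollary}
For a multilinear commutator $w$ and $n\geq1$, the groups $G$ that satisfy
$w^n\equiv1$ and have $w(G)$ locally finite form a variety.
\end{corollary}

\begin{proof}
The class is closed under subgroups and quotients. Let $G$ be a Cartesian
product of its members. A subgroup $H$ generated by finitely many
$\delta_k$-values of $G$, where $k$ is the weight of $w$, has finite image in
each factor and so is residually finite. This is the only use of residual
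finiteness in the preceding proof. Hence $G$ belongs to the class, and
Birkhoff's theorem applies.
\end{proof}

\end{document}
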